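\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\VC{\operatorname{VC}}
\def\Stab{\operatorname{Stab}}
\def\Bohr{\operatorname{Bohr}}
\def\Re{\operatorname{Re}}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\newcommand{\seq}{\subseteq}
\newcommand{\smd}{\mathbin{\triangle}}
\newcommand{\bone}{\boldsymbol{1}}

\title{Stabilizers and Bogolyubov's lemma with two summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a subset of a finite abelian group $G$, with density at least $\frac12-\delta$ and VC-dimension $d$. For $\delta$ smaller than an absolute constant, we show that $A-A$ contains a Bohr set of radius $\frac14$ and rank $1+O(\delta^2d)$. Since $d\leq\log_2|G|$, this is also a theorem about arbitrary sets. In $\F_2^n$ it gives a subspace of codimension $1+O(\delta^2n)$ in $A+A$, which answers a question of Sanders on Green's sumset problem. A version for popular differences is sharp up to a constant factor. In the opposite direction, we disprove the two-summand form of the Polynomial Bogolyubov Conjecture: there are sets of density at least $2^{-L}$ whose sumset occupies a vanishing proportion of every affine subspace of codimension $cL\sqrt{\log L}$.
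\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Bogolyubov's Lemma finds a large Bohr set in $2A-2A$ whenever $A$ is dense in a finite abelian group. For sets of bounded VC-dimension, two summands are enough. Sisask \cite{Sis} proved this for abelian groups, and Conant and Terry \cite{CT} obtained polynomial bounds for sets of small tripling in arbitrary groups. The following is the model case.

\begin{theorem}[Sisask \cite{Sis}; see also \cite{AFZ,CT}]\label{thm:NIP}
If $A\seq\F_2^n$ has density $\alpha>0$ and VC-dimension $d\geq1$, then $A+A$ contains a subspace of codimension $O(d\log(2/\alpha))$.
\end{theorem}

A general set can have $d$ comparable to $n$, and then Theorem \ref{thm:NIP} says nothing. We consider two questions about what survives.

The first is Green's sumset problem \cite[Problem 51]{GrOP}, which asks for the largest subspace that must lie in $A+A$. If the density of $A$ exceeds $\frac12$, then $A+A=\F_2^n$. At density $\frac12-\delta$, Green's version \cite{GrFF} of Ruzsa's niveau sets \cite{Ruz} shows that codimension of order $\delta\sqrt n$ can be necessary. Sanders \cite{SanH} proved that codimension $1$ suffices when $\delta=o(n^{-1/2})$, and that codimension $O(1+n/\log(1/\delta))$ suffices in general. These two bounds are far apart at the critical scale $\delta=C/\sqrt n$, where the first no longer applies and the second is $O(n/\log n)$. Sanders asked whether codimension $O_C(1)$ suffices at this scale \cite[Question 5.1]{SanH}.

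The second question concerns approximate containment. Write $\alpha=2^{-L}$. Using the almost-periodicity method of Croot and Sisask \cite{CS}, Sanders \cite{SanBR} showed that $A+A$ covers $99\%$ of an affine subspace of codimension $O(L^4)$. It follows that $4A$ contains a subspace of that codimension. The Polynomial Bogolyubov Conjecture predicts codimension $O(L)$ for $4A$. It would follow if the bound for $A+A$ could be improved to $O(L)$, and we call this stronger statement the \emph{two-summand form} of the conjecture. By Theorem \ref{thm:NIP}, the two-summand form holds when $d$ is bounded. For recent improvements to Sanders' bounds, see \cite{Fei,HKL,PRS}.

\subsection{Overview}
We answer both questions. Let $\mu$ be the uniform probability measure on $G$, and define the set of \emph{$\eta$-popular differences} by
\[
D_\eta(A)=\{y\in G:\mu(A\cap(A+y))>\eta\}.
\]
Thus $D_0(A)=A-A$. Bohr sets below have radius $\frac14$ (Definition \ref{def:Bohr}).

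\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a finite abelian group, and suppose $\delta,\eta\geq0$ satisfy $\delta^2+\eta\leq10^{-6}$. If $A\seq G$ has VC-dimension $d$ and $\mu(A)\geq\frac12-\delta$, then $D_\eta(A)$ contains a Bohr set of rank at most
\[
1+C(\delta^2+\eta)\,d\ \leq\ 1+C(\delta^2+\eta)\log_2|G|.
\]
\end{theorem}

In $\F_2^n$, taking $\eta=0$ gives a subspace of codimension $1+O(\delta^2n)$ in $A+A$. So the answer to Sanders' question is yes, with codimension $1+O(C^2)$ at density $\frac12-C/\sqrt n$. Both of his bounds follow. In $\Z/N\Z$ with $N$ prime, we obtain arithmetic progressions of polynomial length in $A-A$ at density $\frac12-O(1/\sqrt{\log N})$. When $\eta\geq\delta^2$, the bound in Theorem \ref{thm:main} has the correct order (Proposition \ref{prop:sharp}).

\begin{theorem}\label{thm:counter}
There is an absolute constant $c>0$ such that, for all sufficiently large $L$, there are $n$ and $A\seq\F_2^n$ with $\mu(A)\geq2^{-L}$ for which
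\[
|W\cap(A+A)|\leq e^{-c\sqrt L}\,|W|
\]
for every affine subspace $W$ of codimension at most $cL\sqrt{\log L}$.
\end{theorem}

The closest earlier result we know is due to Hosseini, Kelley, and Lovett \cite{HKL}. They show that $L^1$ almost-periodicity of a fixed convolution power cannot hold in codimension $O(L)$. Theorem \ref{thm:counter} concerns the sumset itself, and therefore also rules out arguments that use unpopular sums.

Two things are not achieved here. We neither prove nor disprove the Polynomial Bogolyubov Conjecture for four or more summands. We also do not determine the answer to Green's problem: at density $\frac12-\delta$, the optimal codimension still lies between the orders $\delta\sqrt n$ and $\delta^2n$.

\subsection{Methods}
Suppose that every Bohr set of rank $t$ contains an unpopular difference. The proof of Theorem \ref{thm:main} plays two facts against each other.

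First, if $y$ and $y_0$ are unpopular, then translation by $y-y_0$ almost preserves $A$. The triangle inequality would let us compose about $1/\delta$ such translations before losing control of $A$. An isoperimetric inequality on the discrete cube lets us compose about $1/\delta^2$ of them, provided the signs are random. Isoperimetry is also the tool behind Sanders' codimension one theorem.

Second, we can choose $y$ so that $y-y_0$ moves $t$ prescribed characters. We sample these characters from the spectrum of $A$. The random walk leaves a typical character of the spectrum almost fixed, so the sampled characters can be detected from the endpoint of the walk. The endpoint therefore carries $\Omega(t/\delta^2)$ bits of information. However, modulo the stabilizer of $A$ it can carry only $O(d)$ bits, by Haussler's Packing Lemma. This use of Haussler's lemma is due to Alon, Fox, and Zhao \cite{AFZ}, and it is central in \cite{CT}. The information count is in the spirit of the entropic proof of Chang's inequality \cite{IMR} and of counting bounds for codewords of low weight \cite{KPS}.

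Theorem \ref{thm:counter} is proved by taking a high power of a small niveau set. The power turns an exponentially rare obstruction into a typical one.

\subsection*{Outline}
Section \ref{sec:pre} collects the preliminaries, and Section \ref{sec:lemmas} contains the two main lemmas. We prove Theorem \ref{thm:main} and its consequences in Section \ref{sec:main}, and Theorem \ref{thm:counter} in Section \ref{sec:counter}. The appendix answers two questions from \cite{CT} about variants of VC-dimension.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and basic definitions}
Except in Remark \ref{rem:nonab} and the appendix, $G$ is a finite abelian group. We write $\widehat G$ for its group of characters, which take values in the unit circle. Fourier coefficients are normalized by $\widehat f(\gamma)=\E_xf(x)\overline{\gamma(x)}$. Logarithms without a subscript are natural.

\begin{definition}\label{def:Bohr}
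For $\Gamma=(\gamma_1,\ldots,\gamma_t)\in\widehat G^t$, the associated \textbf{Bohr set of rank $t$} is
\[
\Bohr(\Gamma)=\{x\in G:\Re\gamma_j(x)\geq0\text{ for all }j\leq t\}.
\]
\end{definition}

After identifying the circle with $\mathbb R/\Z$, this is the usual Bohr set of radius $\frac14$. In $\F_2^n$ it is a subspace of codimension at most $t$.

Suppose $A\seq G$ has density $\alpha\in(0,1)$. The \textbf{spectral distribution} of $A$ is the probability distribution $\pi$ on the nontrivial characters given by
\[
\pi(\gamma)=\frac{|\widehat{\bone_A}(\gamma)|^2}{\alpha(1-\alpha)}.
\]
By Parseval's identity, for every $x\in G$,
\begin{equation}\label{eq:spec}
\E_{\gamma\sim\pi}\gamma(x)=\frac{\mu(A\cap(A+x))-\alpha^2}{\alpha(1-\alpha)}=1-\frac{\mu(A\smd(A+x))}{2\alpha(1-\alpha)}.
\end{equation}

\subsection{VC-dimension and stabilizers}
The \textbf{VC-dimension} of $A\seq G$ is that of the set system $\{A+x:x\in G\}$. It is at most $\log_2|G|$. For $\epsilon\in(0,1)$, set
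\[
\Stab_\epsilon(A)=\{x\in G:\mu(A\smd(A+x))\leq\epsilon\}.
\]
This set is symmetric and contains $0$.

\begin{fact}[\cite{Hau}, {\cite[Lemma 2.2]{AFZ}}]\label{fact:HPL}
If $A\seq G$ has VC-dimension $d$, then $\mu(\Stab_\epsilon(A))\geq(\epsilon/30)^d$.
\end{fact}

\subsection{Isoperimetry}
Given $D\seq\{0,1\}^m$ and $\omega\in D$, let $h_D(\omega)$ be the number of neighbors of $\omega$ outside $D$. Set $h_D(\omega)=0$ for $\omega\notin D$. The next inequality is due to Talagrand \cite{Tal}; see also Bobkov and G\"otze \cite{BG}. We include the short inductive proof.

\begin{lemma}\label{lem:iso}
If $D\seq\{0,1\}^m$ has density $p$, then $\E\sqrt{h_D}\geq p(1-p)$.
\end{lemma}
\begin{proof}
Write $J(p)=p(1-p)$. The case $m=0$ is trivial. For $m\geq1$, let $D_0,D_1\seq\{0,1\}^{m-1}$ be the two slices of $D$, labelled so that their densities satisfy $p_0\geq p_1$. Put $\Delta=p_0-p_1$. On the first slice $h_D=h_{D_0}+\bone_{D_0\setminus D_1}$, and on the second $h_D\geq h_{D_1}$. Apply the triangle inequality to the random vector $(\sqrt{h_{D_0}},\bone_{D_0\setminus D_1})\in\mathbb R^2$. By induction, the average of $\sqrt{h_D}$ on the first slice is at least
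\[
\sqrt{J(p_0)^2+\Delta^2}\geq J(p_0)+\Delta^2/2,
\]
where we used $J(p_0)\leq\frac14$ and $\Delta\leq1$. Therefore
\[
\E\sqrt{h_D}\geq\tfrac12\big(J(p_0)+J(p_1)\big)+\Delta^2/4=J(p).\qedhere
\]
\end{proof}

\subsection{Information}
We write $H$ for Shannon entropy and $I$ for mutual information. We need two standard facts (see \cite{CoTh}).

\begin{fact}\label{fact:info}
All random variables below take finitely many values.
\begin{enumerate}[$(a)$]
\item If $U_1,\ldots,U_r$ are independent, then $\sum_iI(U_i;T)\leq I(U_1,\ldots,U_r;T)$.
\item Let $U'$ have the same distribution as $U$ and be independent of $T$. Then every function $F$ with values in $[-1,1]$ satisfies
\[
I(U;T)\geq\tfrac12\big(\E F(U,T)-\E F(U',T)\big)^2.
\]
\end{enumerate}
\end{fact}

Part $(b)$ is Pinsker's inequality.

\section{Main lemmas}\label{sec:lemmas}

For $s_1,\ldots,s_m\in G$, let $\Sigma(s_1,\ldots,s_m)$ denote the random element
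\[
\sum_{i=1}^m(\omega_i-\omega_i')s_i,
\]
where $\omega$ and $\omega'$ are independent and uniform in $\{0,1\}^m$. For every character $\gamma$,
\begin{equation}\label{eq:prod}
\E\,\gamma(\Sigma(s_1,\ldots,s_m))=\prod_{i=1}^m\frac{1+\Re\gamma(s_i)}2.
\end{equation}
Each factor on the right lies in $[0,1]$.

The first lemma says that a walk built from unpopular differences moves $A$ slowly. Its essential feature is that $\delta$ is multiplied by $\sqrt m$ rather than by $m$.

\begin{lemma}[slow walks]\label{lem:walk}
Suppose $\mu(A)\geq\frac12-\delta$ and $y_0,y_1,\ldots,y_m\in G\setminus D_\eta(A)$. Put $s_i=y_i-y_0$ and $\Sigma=\Sigma(s_1,\ldots,s_m)$. Then
\[
\tfrac12\,\E\,\mu(A\smd(A+\Sigma))\leq\sqrt m\,(4\delta+2\eta)+m\eta.
\]
\end{lemma}
\begin{proof}
Set $B=(A+y_0)\cap(A-y_0)$ and $Z=G\setminus(A\cup B)$. The complement of each set $A\cup(A\pm y_0)$ has measure at most $2\delta+\eta$. Hence $\mu(Z)\leq4\delta+2\eta$.

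\medskip\noindent\textit{Claim.} For each $i$ and each choice of sign, $\mu\{z\in B:z\pm s_i\in A\}\leq\eta$.

\noindent\textit{Proof.} If $z\in B$ and $z+s_i\in A$, then $z-y_0\in A\cap(A-y_i)$. If $z\in B$ and $z-s_i\in A$, then $z+y_0\in A\cap(A+y_i)$. Both intersections have measure at most $\eta$.\hfill$\dashv$\medskip

For $x\in G$, define
\[
D_x=\Big\{\omega\in\{0,1\}^m:x+\sum_i\omega_is_i\notin A\Big\},
\]
and let $p_x$ be its density. The probability that exactly one of $\omega,\omega'$ lies in $D_x$ is $2p_x(1-p_x)$. Averaging over $x$ and applying Lemma \ref{lem:iso}, we obtain
\[
\tfrac12\,\E\,\mu(A\smd(A+\Sigma))=\E_x\,p_x(1-p_x)\leq\E_{x,\omega}\sqrt{h_{D_x}(\omega)}.
\]
Put $z=x+\sum_i\omega_is_i$. This element is uniform in $G$ and independent of $\omega$. The integer $h_{D_x}(\omega)$ is at most $m$, and it vanishes unless $z\in Z\cup B$. Consequently
\[
\sqrt{h_{D_x}(\omega)}\leq\sqrt m\,\bone_Z(z)+\bone_B(z)\sum_{i=1}^m\bone_A\big(z+(-1)^{\omega_i}s_i\big).
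\]
Now take expectations and use the claim.
\end{proof}

The second lemma limits how many sampled characters can be moved by each step of a slow walk.

\begin{lemma}[planted characters]\label{lem:plant}
Let $\pi$ be a probability distribution on $\widehat G$, let $X\seq G$ be nonempty with $X=-X$, and fix $m,t\geq1$. Suppose $s\colon\widehat G^t\to G$ is a function, and that the following hold.
\begin{enumerate}[$(i)$]
\item If $\Gamma=(\gamma_1,\ldots,\gamma_t)$ has distribution $\pi^t$, then $\E\Re\gamma_j(s(\Gamma))\leq\frac18$ for each $j\leq t$.
\item For all $s_1,\ldots,s_m$ in the image of $s$,
\[
\E_{\gamma\sim\pi}\E\,\gamma(\Sigma(s_1,\ldots,s_m))\geq1-\tfrac1{40}.
\]
\item $\E_{\gamma\sim\pi}\E_{x\in X}\gamma(x)\geq1-\frac1{40}$.
\end{enumerate}
Then $mt\leq18\log(1/\mu(X))$.
\end{lemma}
\begin{proof}
Sample $mt$ characters $\gamma_{ij}$ independently from $\pi$, for $i\leq m$ and $j\leq t$. Put $\Gamma_i=(\gamma_{i1},\ldots,\gamma_{it})$ and $s_i=s(\Gamma_i)$, and write $\boldsymbol\Gamma$ for the whole sample. Let
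\[
T=\xi+\sum_{i=1}^m(\omega_i-\omega_i')s_i,
\]
where $\xi$ is uniform in $X$, the vectors $\omega,\omega'$ are uniform in $\{0,1\}^m$, and $\xi,\omega,\omega',\boldsymbol\Gamma$ are independent. Conditionally on $\boldsymbol\Gamma,\omega,\omega'$, the element $T$ is uniform on a translate of $X$. Thus
\begin{equation}\label{eq:upper}
I(\boldsymbol\Gamma;T)\leq H(T)-H(T\mid\boldsymbol\Gamma,\omega,\omega')\leq\log|G|-\log|X|.
\end{equation}

For $\gamma\in\widehat G$, define
\[
a(\gamma)=\E_{x\in X}\gamma(x)\quad\text{and}\quad b(\gamma)=\prod_{i=1}^m\frac{1+\Re\gamma(s_i)}2.
\]
Then $a(\gamma)\in[-1,1]$, since $X$ is symmetric, and $b(\gamma)\in[0,1]$ is a function of $\gamma$ and $\boldsymbol\Gamma$. By \eqref{eq:prod}, we have $\E(\gamma(T)\mid\boldsymbol\Gamma)=a(\gamma)b(\gamma)$.

Let $\gamma'\sim\pi$ be independent of everything else. Since $ab\geq a+b-1$ whenever $a,b\leq1$, assumptions $(ii)$ and $(iii)$ give
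\[
\E\Re\gamma'(T)\geq1-\tfrac1{20}.
\]
For a sampled character $\gamma_{ij}$, we instead keep only the $i$th factor of $b$. By $(i)$,
\[
\E\Re\gamma_{ij}(T)\leq\E\,b(\gamma_{ij})\leq\frac{1+\E\Re\gamma_{ij}(s_i)}2\leq\frac9{16}.
\]
These two expectations differ by more than $\frac13$. By Fact \ref{fact:info}$(b)$, $I(\gamma_{ij};T)\geq\frac1{18}$ for all $i$ and $j$. Fact \ref{fact:info}$(a)$ now gives $I(\boldsymbol\Gamma;T)\geq mt/18$, and the result follows from \eqref{eq:upper}.
\end{proof}

\section{Difference sets near density one half}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:main}}
VC-dimension enters only through the size of one stabilizer. By Fact \ref{fact:HPL}, the quantity $K$ in the next result is at most $d\log3000$. So this result implies Theorem \ref{thm:main}.

\begin{theorem}\label{thm:stab}
Let $G$ be a finite abelian group, and let $\delta,\eta\geq0$ satisfy $\theta:=\delta^2+\eta\leq10^{-6}$. Suppose $A\seq G$ and $\mu(A)\geq\frac12-\delta$. Put
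\[
K=\log\big(1/\mu(\Stab_{1/100}(A))\big).
\]
Then $D_\eta(A)$ contains a Bohr set of rank at most $1+4\cdot10^7\,\theta K$.
\end{theorem}
\begin{proof}
Let $Y=G\setminus D_\eta(A)$ and $\alpha=\mu(A)$. We may assume that $Y$ is nonempty, and we fix $y_0\in Y$. Then $2\alpha-\eta\leq1$. Hence $0.499\leq\alpha\leq0.501$, and in particular $\alpha(1-\alpha)\geq\frac15$. Let $\pi$ be the spectral distribution of $A$, and let $X=\Stab_{1/100}(A)$.

If $\theta>0$, let $m=\lfloor10^{-6}/\theta\rfloor$. If $\theta=0$, let $m$ be any integer larger than $18K$. In either case $m\geq1$ and $m\theta\leq10^{-6}$. Set $t=\lfloor18K/m\rfloor+1$, so that
\[
mt>18K\quad\text{and}\quad t\leq1+4\cdot10^7\,\theta K.
\]

Suppose, toward a contradiction, that every Bohr set of rank $t$ meets $Y$. For each $\Gamma\in\widehat G^t$, choose $y(\Gamma)\in Y\cap\Bohr(\Gamma)$ and define $s(\Gamma)=y(\Gamma)-y_0$. We verify the hypotheses of Lemma \ref{lem:plant}.

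For $(i)$, note that \eqref{eq:spec} gives
\[
1+\E_{\gamma\sim\pi}\gamma(y_0)\leq\frac{\eta+\alpha(1-2\alpha)}{\alpha(1-\alpha)}\leq5(\eta+1.002\,\delta)\leq\frac1{128}.
\]
Since $|1+\gamma(y_0)|^2=2+2\Re\gamma(y_0)$, the Cauchy--Schwarz inequality yields $\E_{\gamma\sim\pi}|1+\gamma(y_0)|\leq\frac18$. Now let $\gamma$ be an entry of $\Gamma$, and write $y=y(\Gamma)$. Then $\Re\gamma(y)\geq0$, so
\[
\Re\gamma(y-y_0)=\Re\Big(\gamma(y)\big(1+\overline{\gamma(y_0)}\big)\Big)-\Re\gamma(y)\leq|1+\gamma(y_0)|.
\]
Taking expectations proves $(i)$.

For $(ii)$, fix $s_1,\ldots,s_m$ in the image of $s$, and let $\Sigma=\Sigma(s_1,\ldots,s_m)$. By \eqref{eq:spec} and Lemma \ref{lem:walk},
\[
1-\E_{\gamma\sim\pi}\E\,\gamma(\Sigma)\leq5\big(\sqrt m\,(4\delta+2\eta)+m\eta\big)\leq5\big(4\sqrt{m\theta}+3m\theta\big)<\tfrac1{40}.
\]

For $(iii)$, equation \eqref{eq:spec} gives $1-\E_{\gamma\sim\pi}\gamma(x)\leq\frac52\cdot\frac1{100}=\frac1{40}$ for every $x\in X$.

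Lemma \ref{lem:plant} now yields $mt\leq18K$, a contradiction.
\end{proof}

\subsection{Consequences}
Since the stabilizer contains $0$, we always have $K\leq\log|G|$.

\begin{corollary}\label{cor:F2}
If $A\seq\F_2^n$ is nonempty and $\mu(A)\geq\frac12-\delta$, then $A+A$ contains a subspace of codimension at most $1+4\cdot10^7\,\delta^2n$.
\end{corollary}
\begin{proof}
If $\delta\leq10^{-3}$, apply Theorem \ref{thm:stab} with $\eta=0$. Otherwise the stated bound exceeds $n$, and the zero subspace suffices.
\end{proof}

\begin{corollary}\label{cor:AP}
Let $N$ be prime and $0\leq\delta\leq10^{-3}$. If $A\seq\Z/N\Z$ and $\mu(A)\geq\frac12-\delta$, then $A-A$ contains an arithmetic progression of length at least $\frac18N^{1/t}$, where $t\leq1+4\cdot10^7\,\delta^2\log N$.
\end{corollary}
\begin{proof}
Theorem \ref{thm:stab} gives $\Bohr(\Gamma)\seq A-A$ for some $\Gamma$ of length $t$ satisfying the stated bound. Let $Q=\lceil N^{1/t}\rceil-1$, so that $Q^t<N$ and $Q\geq\frac12N^{1/t}$. By the pigeonhole principle, there is $x\neq0$ such that $|\arg\gamma(x)|\leq2\pi/Q$ for every entry $\gamma$ of $\Gamma$. The elements $jx$ with $|j|\leq Q/4$ are distinct and lie in $\Bohr(\Gamma)$. There are at least $Q/4$ of them.
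\end{proof}

For comparison, Green \cite{GrAP} obtains progressions of length $\exp(c\sqrt{\log N})$ at any fixed density. Corollary \ref{cor:AP} gives longer ones when $\delta=o((\log N)^{-1/4})$.

\subsection{Sharpness}
Write $|x|$ for the Hamming weight of $x$. We use the following elementary observation, here and in Section \ref{sec:counter}.

\begin{fact}\label{fact:weight}
An affine subspace of $\F_2^m$ of codimension $r$ contains a vector of weight at least $m-r$.
\end{fact}
\begin{proof}
It projects onto some set of $m-r$ coordinates. Take a preimage of the all-ones vector.
\end{proof}

\begin{proposition}\label{prop:sharp}
For every $n\geq3$, there is $A\seq\F_2^n$ of density $\frac12$ such that, for every $\eta\in(0,\frac12)$, each subspace contained in $D_\eta(A)$ has codimension greater than $\eta n/2$.
\end{proposition}
\begin{proof}
Choose $k$ maximal with $2^k+k\leq n$, and put $m=2^k$. Then $m>n/4$. Write $\F_2^n=\F_2^m\times\F_2^k\times\F_2^{n-m-k}$, and index the coordinates of $\F_2^m$ by the elements of $\F_2^k$. Let
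\[
A=\{(x,j,z):x_j=0\}.
\]
For $y=(u,0,0)$, we have $\mu(A\cap(A+y))=(m-|u|)/(2m)$. Suppose $W\seq D_\eta(A)$ is a subspace of codimension $r$. By Fact \ref{fact:weight}, $W$ contains some $(u,0,0)$ with $|u|\geq m-r$. Hence $r/(2m)>\eta$, and so $r>\eta n/2$.
\end{proof}

So if $\max\{\delta^2,1/n\}\leq\eta\leq\frac12\cdot10^{-6}$, then the least codimension that can be guaranteed in $D_\eta(A)$, over all $A\seq\F_2^n$ of density at least $\frac12-\delta$, has order exactly $\eta n$.

\begin{remark}\label{rem:nonab}
Commutativity cannot be dropped from Theorem \ref{thm:main}, even when $\delta=\eta=0$. Let $G$ be a large alternating group, and let $y\in G$ be an involution. Form $A$ by choosing one element from each pair $\{g,yg\}$. Then $\mu(A)=\frac12$ and $y\notin AA^{-1}$. But $G$ has no nontrivial representation of bounded degree, so every Bohr neighborhood of bounded complexity, in the sense of \cite{CT}, is all of $G$.
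\end{remark}

\section{The two-summand form of Polynomial Bogolyubov}\label{sec:counter}

The building block is the niveau set of \cite{Ruz,GrFF}. Its density is bounded below by a constant, but its sumset misses a point of every affine subspace of codimension $\sqrt m$.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Put $N=\lfloor L/3\rfloor$, $m=\lfloor\frac12\log_2N\rfloor$, and $\rho=\lfloor\sqrt m\rfloor$. Define
\[
B=\{x\in\F_2^m:|x|<(m-\rho)/2\}\quad\text{and}\quad E=\{y\in\F_2^m:|y|\geq m-\rho\}.
\]
Then $(B+B)\cap E=\emptyset$. By the central limit theorem, the density of $B$ tends to the probability that a standard Gaussian is less than $-1$. This probability exceeds $\frac18$. So for large $L$, the Cartesian power $A=B^N\seq(\F_2^m)^N$ has density at least $8^{-N}\geq2^{-L}$.

Let $W$ be an affine subspace of codimension at most $\rho N/2$, and let $V$ be the linear subspace parallel to $W$. For $i\leq N$, define
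\[
V_i=\{v_i:(v_1,\ldots,v_N)\in V\text{ and }v_1=\cdots=v_{i-1}=0\}\seq\F_2^m.
\]
Then $\sum_i\dim V_i=\dim V$, so the codimensions of the spaces $V_i$ in $\F_2^m$ sum to at most $\rho N/2$. Call $i$ \emph{good} if $V_i$ has codimension at most $\rho$. At least $N/2$ indices are good.

Choose $(y_1,\ldots,y_N)$ uniformly from $W$. Conditionally on $y_1,\ldots,y_{i-1}$, the block $y_i$ is uniform on a coset of $V_i$. If $i$ is good, then this coset meets $E$ by Fact \ref{fact:weight}. So the conditional probability that $y_i\in E$ is at least $2^{-m}\geq N^{-1/2}$. No element of $A+A$ has a block in $E$, and therefore
\[
\frac{|W\cap(A+A)|}{|W|}\leq\big(1-N^{-1/2}\big)^{N/2}\leq e^{-\sqrt N/2}.
\]
Finally, $\rho N/2\geq cL\sqrt{\log L}$ and $\sqrt N/2\geq c\sqrt L$ for a suitable absolute constant $c>0$.
\end{proof}

\begin{remark}
Taking the product of $A$ with a vector space gives examples in every larger dimension. So Theorem \ref{thm:counter} does not depend on $n$ being small in terms of $L$. It shows that the Polynomial Bogolyubov Conjecture for $4A$ cannot be proved by finding an affine subspace of codimension $O(L)$ that is mostly covered by $A+A$. It also shows that the dependence on $d$ in Theorem \ref{thm:NIP} cannot be removed, even if one only asks $A+A$ to cover a fixed positive proportion of an affine subspace.
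\end{remark}

\appendix
\section{Variants of VC-dimension}

For subsets $A,B$ of an arbitrary group $G$, let $\VC^\ell_B(A)$ and $\VC^r_B(A)$ be the VC-dimensions of $\{xA:x\in B\}$ and $\{Ax:x\in B\}$, respectively. Conant and Terry \cite[Section 2.2]{CT} leave open whether $\VC^\ell_G(A)$ is bounded in terms of $\VC^\ell_A(A)$, and whether $\VC^\ell_A(A)$ and $\VC^r_A(A)$ are comparable. Both questions have a negative answer.

\begin{proposition}
For every $d\geq1$, there is a finite subset $A$ of a free group $G$ such that $\VC^\ell_A(A)\leq2$, $\VC^r_A(A)\geq d$, and $\VC^\ell_G(A)>\log_2d-1$.
\end{proposition}
\begin{proof}
Let $G$ be freely generated by $w_1,\ldots,w_d$ together with elements $a_I$ for $I\seq\{1,\ldots,d\}$. Define
\[
A=\{a_I:I\seq\{1,\ldots,d\}\}\cup\{w_ia_I^{-1}:i\in I\}.
\]
Then $w_i\in Aa_I$ if and only if $i\in I$, so $\VC^r_A(A)\geq d$. The bound on $\VC^\ell_G(A)$ follows from the duality inequality $\VC^r_G(A)<2^{\VC^\ell_G(A)+1}$ (see \cite[Appendix]{CT}).

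Now consider a product $xu$ with $x,u\in A$. Cancellation occurs only when $x=w_ia_I^{-1}$ and $u=a_I$, in which case $xu=w_i$. In every other case, $xu$ is a reduced word of length at least $2$ whose first two letters determine $x$. So for distinct $x,x'\in A$, the set $xA\cap x'A$ is either empty or of the form $\{w_i\}$. If three points were shattered, then two distinct translates would share two points. Hence $\VC^\ell_A(A)\leq2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFZ} N. Alon, J. Fox, and Y. Zhao, \emph{Efficient arithmetic regularity and removal lemmas for induced bipartite patterns}, Discrete Anal. (2019), Paper No. 3.

\bibitem{BG} S. G. Bobkov and F. G\"otze, \emph{Discrete isoperimetric and Poincar\'e-type inequalities}, Probab. Theory Related Fields \textbf{114} (1999), 245--277.

\bibitem{CT} G. Conant and C. Terry, \emph{Stabilizers and NIP arithmetic regularity}, arXiv:2509.04271, 2025.

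\bibitem{CoTh} T. M. Cover and J. A. Thomas, \emph{Elements of information theory}, 2nd ed., Wiley, 2006.

\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{Fei} Y. Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354, 2026.

\bibitem{GrAP} B. Green, \emph{Arithmetic progressions in sumsets}, Geom. Funct. Anal. \textbf{12} (2002), 584--597.

\bibitem{GrFF} B. Green, \emph{Finite field models in additive combinatorics}, Surveys in combinatorics 2005, Cambridge Univ. Press, 2005, pp. 1--27.

\bibitem{GrOP} B. Green, \emph{100 open problems}, manuscript.

\bibitem{Hau} D. Haussler, \emph{Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension}, J. Combin. Theory Ser. A \textbf{69} (1995), 217--232.

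\bibitem{HKL} K. Hosseini, Z. Kelley, and S. Lovett, \emph{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344, 2026.

\bibitem{IMR} R. Impagliazzo, C. Moore, and A. Russell, \emph{An entropic proof of Chang's inequality}, SIAM J. Discrete Math. \textbf{28} (2014), 173--176.

\bibitem{KPS} S. Khanna, A. Putterman, and M. Sudan, \emph{Code sparsification and its applications}, Proceedings of SODA 2024.

\bibitem{PRS} J. Polcyn, C. Reiher, and T. Schoen, \emph{The last Schoen theorem}, arXiv:2612.02101, 2026.

\bibitem{Ruz} I. Z. Ruzsa, \emph{Arithmetic progressions in sumsets}, Acta Arith. \textbf{60} (1991), 191--202.

\bibitem{SanH} T. Sanders, \emph{Green's sumset problem at density one half}, Acta Arith. \textbf{146} (2011), 91--101.

\bibitem{SanBR} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{Sis} O. Sisask, \emph{Convolutions of sets with bounded VC-dimension are uniformly continuous}, Discrete Anal. (2021), Paper No. 1.

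\bibitem{Tal} M. Talagrand, \emph{Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem}, Geom. Funct. Anal. \textbf{3} (1993), 295--314.

\end{thebibliography}
\end{document}
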